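\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath, amssymb, mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sO}{\mathcal{O}}
\DeclareMathOperator{\gdeg}{gdeg}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lk}{Lk}

\title[Perverse sheaves on surfaces]{Perverse Sheaves on Surfaces with Infinite Fundamental Group}
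\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a smooth complex projective surface with infinite fundamental group and no rational curves, every perverse sheaf over every field has non-negative Euler characteristic. This proves the two-dimensional case of a conjecture of Liu-Maxim-Wang and Arapura-Wang, with arbitrary coefficients and with no linearity assumption on the fundamental group. The main step is an inequality which bounds the total negativity of the conormal varieties of all curves by the second Chern number. A relative version of the theorem gives new cases of the conjecture in all higher dimensions.
\end{abstract}

\maketitle

\section{Introduction}

A perverse sheaf on a complex affine torus or on an abelian variety has non-negative Euler characteristic \cite{GL, FK}. On a torus, this is a numerical consequence of the $t$-exactness of the Mellin transformation of Gabber-Loeser. In \cite{LMWb}, Liu, Maxim and Wang extended this $t$-exactness, with arbitrary coefficients, to a class of Stein manifolds with non-abelian fundamental groups, which they view as the affine analogues of aspherical projective manifolds. Their proof applies Artin's vanishing theorem to the strata of a compactification, so it is not available in the compact case. The inequality itself is still expected to hold.

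All varieties in this paper are complex, and $\K$ is an arbitrary field. Recall that a projective manifold $X$ has \emph{large fundamental group} if, for every irreducible subvariety $Z$ of positive dimension, the fundamental group of the normalization of $Z$ has infinite image in $\pi_1(X)$. Aspherical projective manifolds have this property.

\begin{conj}\label{conj}
Let $X$ be a projective manifold with large fundamental group. Then $\chi(X,\sP)\geq 0$ for every $\K$-perverse sheaf $\sP$ on $X$.
\end{conj}

This strengthens the Singer-Hopf conjecture for projective manifolds. It originates in \cite[Section 6]{LMWa} and \cite[Conjecture 1.2]{AW}, and it is stated for large fundamental groups in \cite[Conjecture 1.2]{DW}. It holds when the cotangent bundle is nef \cite[Proposition 3.6]{LMWa}. Extending work of Arapura-Wang \cite{AW}, Deng and Wang \cite{DW} proved it when $\pi_1(X)$ has a large linear representation.

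Our main result settles the conjecture for surfaces, under a weaker hypothesis.

\begin{thm}\label{thm_main}
Let $X$ be a smooth projective surface with infinite fundamental group, and let $\K$ be any field. The following conditions are equivalent.
\begin{enumerate}
\item $X$ contains no rational curve, i.e., every morphism $\P^1\to X$ is constant.
\item $\chi(X,\sP)\geq 0$ for every $\K$-perverse sheaf $\sP$ on $X$.
\end{enumerate}
In particular, Conjecture \ref{conj} holds in dimension two, in every characteristic.
\end{thm}

\begin{remark}\label{remark_HW}
The group $\pi_1(X)$ need not be linear or residually finite, and it may have Kazhdan's property (T). For instance, Hu and Wu \cite{HW} construct surfaces with Stein universal cover whose fundamental group has no nontrivial finite quotient, and hence no nontrivial linear representation. Theorem \ref{thm_main} applies to these surfaces, while \cite{DW} does not.
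\end{remark}

Theorem \ref{thm_main} is a special case of a relative statement. Let us call a projective variety, possibly singular or reducible, \emph{$\K$-nonnegative} if all $\K$-perverse sheaves on it have non-negative Euler characteristic.

\begin{thm}\label{thm_rel}
Let $X$ be a smooth projective surface with infinite fundamental group and no rational curves. Let $f\colon Y\to X$ be a morphism from a projective variety. If all fibers of $f$ are $\K$-nonnegative, then so is $Y$.
\end{thm}

As an application, Conjecture \ref{conj} holds for every manifold with a finite morphism to a product of such surfaces (Corollary \ref{cor_product}). We also obtain a sharp bound for the mod $p$ homology of the links of singularities of their branched covers (Corollary \ref{cor_links}). We do not prove the conjecture in general in dimension three or more.

The results of \cite{LMWa, AW, DW} quoted above rest on showing that each conormal variety meets the zero section of the cotangent bundle non-negatively. For an irreducible curve $C$, this intersection number is the \emph{Gaussian degree}
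\[
\gdeg(C)=2g(C)-2-\kappa(C),
\]
where $g(C)$ is the geometric genus and $\kappa(C)$ is the sum of $\mathrm{mult}(\gamma)-1$ over all local branches $\gamma$ of $C$. On the surfaces of Theorem \ref{thm_rel}, it can be negative (Example \ref{ex_cusp}). The key step in our proof is to bound the total negativity.

\begin{thm}\label{thm_ineq}
Let $X$ be a smooth projective surface with infinite fundamental group and no rational curves. For any distinct irreducible curves $C_1,\ldots,C_n\subset X$,
\[
c_2(X)+\sum_{i=1}^n\gdeg(C_i)\geq 0.
\]
In particular, at most $c_2(X)$ irreducible curves in $X$ have negative Gaussian degree.
\end{thm}

The fundamental group enters only once. We apply the method of Nori \cite{No} and Napier-Ramachandran \cite{NR} to the diagonal of $X\times X$, and deduce that the cotangent bundle is pseudo-effective. We then restrict to the zero divisor of a twisted symmetric differential and use the Bogomolov-Sommese theorem, following the pattern of Miyaoka's proof of $c_1^2\leq 3c_2$ \cite{Mi}. Symmetric differentials were used to bound curves on surfaces in \cite{Bo, Mi2}. The new ingredient here is a calculation with the contact form along Legendrian curves with arbitrary singularities (Proposition \ref{prop_contact}). It charges each conormal variety against $c_2(X)$ with coefficient one, which is the coefficient that perverse sheaves require.

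For the formalism of constructible complexes and vanishing cycles, we refer to \cite{BBD, KS, Schu, Di}.

\section{Preliminaries}

\subsection{Characteristic cycles and Gaussian degrees}
Let $S$ be a projective manifold. For an irreducible subvariety $Z\subset S$ with local Euler obstruction $\Eu_Z$, set
\[
\gdeg(Z)\coloneqq(-1)^{\dim Z}\chi(S,\Eu_Z).
\]
This is the intersection number of the conormal variety $T_Z^*S$ with the zero section. It equals $1$ for a point, and $c_2(Z)$ for a smooth surface. The Euler obstruction of a curve is its multiplicity, so for curves we recover the formula in the introduction.

For $\sF\in D^b_c(S,\K)$, the characteristic cycle $\sum_Z m_Z(\sF)\,T^*_ZS$ is determined by
\begin{equation}\label{eq_local}
\chi(\sF_x)=\sum_Z m_Z(\sF)\,(-1)^{\dim Z}\Eu_Z(x)\qquad\text{for all } x\in S.
\end{equation}
Integration with respect to the Euler characteristic gives Kashiwara's index formula
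\begin{equation}\label{eq_index}
\chi(S,\sF)=\sum_Z m_Z(\sF)\gdeg(Z).
\end{equation}

The multiplicities are computed by vanishing cycles (see \cite[Chapter 5]{Schu} or \cite[Section 4.3]{Di}). Fix a Whitney stratification adapted to $\sF$, and let $Z$ be the closure of a stratum containing a point $x$. Let $h$ be a holomorphic stratified Morse function near $x$, with $h(x)=0$ and with $x$ as its only stratified critical point. Then
\begin{equation}\label{eq_morse}
m_Z(\sF)=\chi\big(({}^p\varphi_h\sF)_x\big).
\end{equation}
Here ${}^p\varphi_h$ is the vanishing cycle functor, shifted so that it preserves perverse sheaves. It commutes with proper pushforward, and ${}^p\varphi_h\sF$ is supported on the stratified critical locus of $h$. These last properties hold for any holomorphic function on any analytic variety.

\subsection{Restriction of perverse sheaves to hypersurfaces}
Pushforward by a finite morphism preserves perverse sheaves and their cohomology. Hence a variety with a finite morphism to a $\K$-nonnegative variety is itself $\K$-nonnegative. We will also use the following standard fact.

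\begin{lemma}\label{lemma_restrict}
Let $i\colon Y'\hookrightarrow Y$ be a closed subvariety which is locally the zero set of one function. If no simple constituent of a perverse sheaf $\sP$ on $Y$ is supported in $Y'$, then $i^*\sP[-1]$ is perverse.
\end{lemma}
\begin{proof}
The inclusion of $Y\setminus Y'$ is an affine morphism. Therefore $i^*\sP$ has perverse cohomology only in degrees $-1$ and $0$ (see \cite[Corollaire 4.1.10]{BBD}). The term in degree $0$ is the largest quotient of $\sP$ supported in $Y'$, which is zero by assumption.
\end{proof}

\subsection{The threefold of tangent lines}\label{sec_P}
Let $X$ be a smooth projective surface. Let $\pi\colon P\to X$ be the $\P^1$-bundle of tangent lines, that is, of rank one quotients of $\Omega^1_X$. Its tautological sequence is
\[
0\to L\to\pi^*\Omega^1_X\to H\to 0,
\]
and $\pi_*H^{\otimes m}=\Sym^m\Omega^1_X$. In additive notation, we have $L+H=\pi^*K_X$ and $L\cdot H=\pi^*c_2(X)$. The relative canonical bundle is $L-H$, so
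\begin{equation}\label{eq_KP}
K_P=2L.
\end{equation}
Since $L$ has degree $-1$ on the fibers of $\pi$, for any $\Q$-divisors $M,N$ on $X$ we get
\begin{equation}\label{eq_numbers}
\begin{aligned}
L^2\cdot H&=-c_2(X), &\qquad L^2\cdot\pi^*M&=-K_X\cdot M,\\
L\cdot H\cdot\pi^*N&=0, & L\cdot\pi^*M\cdot\pi^*N&=-M\cdot N.
\end{aligned}
\end{equation}

The \emph{contact form} of $P$ is the composition
\[
\vartheta\colon L\to\pi^*\Omega^1_X\to\Omega^1_P.
\]
An irreducible curve in $P$ is \emph{Legendrian} if $\vartheta$ pulls back to zero on its normalization.

Let $C\subset X$ be an irreducible curve with normalization $\nu\colon\bar C\to X$. The image of $\nu^*\Omega^1_X\to\Omega^1_{\bar C}$ is $\Omega^1_{\bar C}(-R)$, where $R$ is an effective divisor of degree $\kappa(C)$. This quotient defines a lift $\bar C\to P$, whose image $\Lambda_C$ is a Legendrian curve birational to $C$. By construction,
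\begin{equation}\label{eq_lift}
H\cdot\Lambda_C=\gdeg(C)\qquad\text{and}\qquad\pi^*M\cdot\Lambda_C=M\cdot C.
\end{equation}

Finally, we recall the Bogomolov-Sommese theorem in the form that we need.

\begin{thm}\label{thm_BS}
(\cite[Corollary 6.9]{EV}) Let $Z$ be a smooth projective surface, and let $B\subset Z$ be a simple normal crossing divisor. A line bundle with a nonzero morphism to $\Omega^1_Z(\log B)$ is not big.
\end{thm}

\section{Pseudo-effectivity of the cotangent bundle}

\begin{defn}\label{defn_pseff}
The cotangent bundle of a projective manifold $X$ is \emph{pseudo-effective} if there is an ample line bundle $A$ such that
\[
H^0(X,\Sym^m\Omega^1_X\otimes A)\neq 0\qquad\text{for infinitely many } m.
\]
\end{defn}

The next result is the weak Lefschetz argument of Napier-Ramachandran \cite{NR}, applied to the diagonal. We include the proof for completeness.

\begin{prop}\label{prop_pseff}
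A projective manifold $X$ with infinite fundamental group has pseudo-effective cotangent bundle.
\end{prop}
\begin{proof}
Let $\tilde X$ be the universal cover, and consider the connected covering
\[
q\colon T\coloneqq(\tilde X\times\tilde X)/\pi_1(X)\longrightarrow X\times X,
\]
where the action is diagonal. It has infinitely many sheets. The diagonal of $\tilde X\times\tilde X$ descends to a compact submanifold $\Delta\cong X$ of $T$, with conormal bundle $\Omega^1_X$.

Fix a K\"ahler form $\omega$ on $X\times X$. Choose local coordinates $z$ centered at a point $z_0\in X\times X$, and a cut-off function $\rho$ which is supported in the coordinate ball and equals $1$ near $z_0$. For $0\leq\delta\leq1$, set
\[
\psi_\delta=2\dim X\cdot\rho\log(|z|^2+\delta).
\]
The forms $i\partial\bar\partial\psi_\delta$ are bounded below independently of $\delta$. So there is an ample line bundle $A_0$ on $X$ such that, for $B=A_0\boxtimes A_0$, the bundle $B\otimes K_{X\times X}^{-1}$ has a smooth metric whose curvature $\Theta$ satisfies $i\Theta+i\partial\bar\partial\psi_\delta\geq\omega$ for all $\delta$.

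Let $t\in q^{-1}(z_0)$. Let $\sigma$ be a compactly supported smooth section of $q^*B$ which is holomorphic and nonzero near $t$, and is zero near the other points of $q^{-1}(z_0)$. The metric $q^*\omega$ is complete. Apply the $L^2$ estimate for $\bar\partial$ (see \cite{De}) with the weights $q^*\psi_\delta$, and take a weak limit as $\delta\to0$. This gives a section $u$ of $q^*B$ with
\[
\bar\partial u=\bar\partial\sigma\qquad\text{and}\qquad\int_T|u|^2e^{-q^*\psi_0}<\infty.
\]
Near each point of $q^{-1}(z_0)$, the section $u$ is holomorphic and the weight is not integrable. Thus $u$ vanishes on $q^{-1}(z_0)$. The holomorphic section $\sigma-u$ is therefore nonzero at $t$, and zero at all other points of the fiber. Varying $t$, we see that $H^0(T,q^*B)$ is infinite-dimensional.

Filter this space by the order of vanishing along $\Delta$. Since $T$ is connected, every nonzero section has finite order. The $m$-th graded piece embeds in the finite-dimensional space $H^0(X,\Sym^m\Omega^1_X\otimes A_0^{\otimes2})$. Hence infinitely many of these spaces are nonzero.
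\end{proof}

\section{The contact form along Legendrian curves}

We keep the notations of Section \ref{sec_P}. In this section, $X$ is any smooth projective surface, and we prove the following.

\begin{prop}\label{prop_contact}
Let $\Lambda=\Lambda_1+\cdots+\Lambda_n$ be a sum of distinct Legendrian curves in $P$, each of geometric genus at least one. Let $D\subset P$ be an irreducible surface which dominates $X$. Then there are a resolution of singularities $Z\to D$ and an effective divisor $W$ on $Z$, such that the divisor $\xi=L|_Z+W$ is not big and
\begin{equation}\label{eq_xi}
\xi^2\geq L^2\cdot D-D\cdot\Lambda.
\end{equation}
\end{prop}

We begin by resolving $\Lambda$. Choose a sequence
\[
P_s\to P_{s-1}\to\cdots\to P_0=P,
\]
where $P_j\to P_{j-1}$ is the blow-up of a point $q_j$ on the strict transform of $\Lambda$. Let $F_j$ be its exceptional divisor. We use the same letter for a divisor and for its total transforms on later blow-ups. On $P_j$, set
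\[
R_j=F_1+\cdots+F_j,
\]
and let $G_j$ be the reduced divisor with the same support. Then $G_j$ has simple normal crossings. We may assume that the strict transforms $\Lambda_i'\subset P_s$ are smooth and pairwise disjoint, and that they meet $G_s$ transversally at smooth points of $G_s$. By \eqref{eq_KP},
\begin{equation}\label{eq_KPs}
K_{P_s}=2L',\qquad\text{where } L'\coloneqq L+R_s.
\end{equation}
The next lemma shows that the contact form survives as a logarithmic form defined on this square root of the canonical bundle.

\begin{lemma}\label{lemma_log}
The contact form extends to a morphism $L'\to\Omega^1_{P_s}(\log G_s)$.
\end{lemma}
\begin{proof}
The assertion is local over $P$. We may thus trivialize $L$, and regard $\vartheta$ as a holomorphic one-form. We show by induction on $j$ that, on $P_j$,
\begin{itemize}
\item[(a)] $d\vartheta$ is a section of $\Omega^2(\log G_j)(-R_j-G_j)$;
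\item[(b)] $\vartheta$ is a section of $\Omega^1(\log G_j)(-R_j)$.
\end{itemize}
There is nothing to prove for $j=0$. Assume both statements on $P_j$, and write $q=q_{j+1}$ and $F=F_{j+1}$. Choose coordinates $z_1,z_2,z_3$ at $q$ such that
\[
G_j=\{z_1\cdots z_k=0\}\qquad\text{and}\qquad R_j=\mathrm{div}(z^b),\quad z^b=z_1^{b_1}\cdots z_k^{b_k}.
\]
Here $0\leq k\leq3$ and all $b_i$ are positive. The coefficient of $F$ in $R_{j+1}$ is $|b|+1$, where $|b|=b_1+\cdots+b_k$.

Let $e_i=dz_i/z_i$ for $i\leq k$, and $e_i=dz_i$ for $i>k$. Each $e_i$ pulls back to a section of $\Omega^1(\log G_{j+1})$, and for $i>k$ this section vanishes along $F$. Since the sheaves involved are locally free, we only need to check the orders of $d\vartheta$ and $\vartheta$ along $F$, as logarithmic forms.

By (a), the form $d\vartheta$ is $z^bz_1\cdots z_k$ times a holomorphic combination of the $e_i\wedge e_l$. Each of these products has at least $2-k$ factors of index greater than $k$. So the order of $d\vartheta$ along $F$ is at least
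\[
|b|+k+\max(0,2-k)\geq|b|+2.
\]
This proves (a) on $P_{j+1}$.

By (b), we can write $\vartheta=z^b\sum_i a_ie_i$ with $a_i$ holomorphic. To prove (b) on $P_{j+1}$, it suffices to show that $a_i(q)=0$ for $i\leq k$. We may assume $k\geq1$. For $i<l\leq k$, the coefficient of $e_i\wedge e_l$ in $z^{-b}d\vartheta$ is
\[
b_ia_l-b_la_i+z_i\frac{\partial a_l}{\partial z_i}-z_l\frac{\partial a_i}{\partial z_l}.
\]
It vanishes at $q$ by (a). Hence there is a constant $c$ such that $a_i(q)=cb_i$ for all $i\leq k$.

Now let $\gamma$ parametrize a branch at $q$ of the strict transform of $\Lambda$. This branch is not contained in $G_j$, so $z_i\circ\gamma$ has finite order $n_i\geq1$ for $i\leq k$. The Legendrian condition gives $\gamma^*(z^{-b}\vartheta)=0$. Taking the residue, we find
\[
0=\sum_{i\leq k}a_i(q)\,n_i=c\sum_{i\leq k}b_in_i.
\]
Thus $c=0$, which completes the induction.
\end{proof}

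\begin{proof}[Proof of Proposition \ref{prop_contact}]
Let $\hat P\to P_s$ be the blow-up of the smooth curve $\Lambda'=\sum_i\Lambda_i'$, with exceptional divisor $E=\sum_iE_i$. Then $G_s+E$ has simple normal crossings on $\hat P$. We claim that the contact form extends to a morphism
\begin{equation}\label{eq_extend}
L'+E\to\Omega^1_{\hat P}\big(\log(G_s+E)\big).
\end{equation}
Near a point of $\Lambda'$, choose coordinates with $\Lambda'=\{z_2=z_3=0\}$, such that $G_s$ is either empty or equal to $\{z_1=0\}$. Let $e_1$ be $dz_1$ or $dz_1/z_1$, respectively. By Lemma \ref{lemma_log}, a local generator of $L'$ maps to a form
\[
a_1e_1+a_2\,dz_2+a_3\,dz_3
\]
with holomorphic coefficients. Since $\Lambda$ is Legendrian, $a_1$ lies in the ideal $(z_2,z_3)$. So each of the three terms vanishes along $E$ as a logarithmic form, and the claim follows.

Let $D'\subset P_s$ and $\hat D\subset\hat P$ be the strict transforms of $D$. Choose a resolution $Z\to\hat D$ on which the reduced preimage $B$ of $G_s+E$ is a simple normal crossing divisor. Set
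\[
W=(R_s+E)|_Z,\qquad\text{so that}\qquad\xi=(L'+E)|_Z.
\]
The divisor $W$ is effective. Pulling back \eqref{eq_extend} gives a morphism $\xi\to\Omega^1_Z(\log B)$. It is nonzero, because $Z\to X$ is generically \'etale and $L\to\pi^*\Omega^1_X$ is injective. By Theorem \ref{thm_BS}, $\xi$ is not big.

It remains to compute $\xi^2$. Let $\mu_j\geq0$ and $\lambda_j\geq1$ be the multiplicities at $q_j$ of the strict transforms of $D$ and $\Lambda$, respectively. On $P_s$ we have
\[
D'=D-\sum_j\mu_jF_j,\qquad F_j^3=1,\qquad F_j\cdot\Lambda'=\lambda_j.
\]
Moreover, the product of $F_j$ with any other $F_l$, or with a divisor pulled back from $P$, is zero. Therefore,
\begin{equation}\label{eq_points}
L'^2\cdot D'-D'\cdot\Lambda'=L^2\cdot D-D\cdot\Lambda+\sum_j\mu_j(\lambda_j-1).
\end{equation}

On $\hat P$ we have $\hat D=D'-\sum_i\nu_iE_i$ with $\nu_i\geq0$. For divisors $\alpha,\beta$ pulled back from $P_s$,
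\[
\alpha\cdot\beta\cdot E_i=0\qquad\text{and}\qquad\alpha\cdot E_i^2=-\alpha\cdot\Lambda_i'.
\]
Let $g_i$ be the genus of $\Lambda_i'$. By adjunction and \eqref{eq_KPs},
\[
E_i^3=-\deg N_{\Lambda_i'/P_s}=2L'\cdot\Lambda_i'-(2g_i-2).
\]
Hence
\begin{equation}\label{eq_curves}
\begin{split}
\xi^2&=(L'+E)^2\cdot\Big(D'-\sum_i\nu_iE_i\Big)\\
&=L'^2\cdot D'-D'\cdot\Lambda'-\sum_i\nu_i\big(2L'\cdot E_i^2+E_i^3\big)\\
&=L'^2\cdot D'-D'\cdot\Lambda'+\sum_i\nu_i(2g_i-2).
\end{split}
\end{equation}
Since $\lambda_j\geq1$ and $g_i\geq1$, the inequality \eqref{eq_xi} follows from \eqref{eq_points} and \eqref{eq_curves}.
\end{proof}

\section{Euler characteristics of perverse sheaves}

We first combine the two previous sections.

\begin{proof}[Proof of Theorem \ref{thm_ineq}]
Since $X$ has no rational curves, $K_X$ is nef and $X$ is not ruled. In particular, $c_2(X)\geq0$ by Castelnuovo's theorem. After discarding the curves of non-negative Gaussian degree, we may therefore assume that $n\geq1$ and $\gdeg(C_i)<0$ for all $i$. Each $C_i$ then has positive geometric genus and is singular, so its arithmetic genus is at least two.

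Set $N=K_X+C_1+\cdots+C_n$. By adjunction,
\[
N\cdot C_i\geq(K_X+C_i)\cdot C_i>0.
\]
It follows that $N$ is nef, and that $N^2\geq\sum_iN\cdot C_i>0$.

Let $A$ be the ample line bundle given by Proposition \ref{prop_pseff}. Choose $m>0$ such that $|mH+\pi^*A|$ is nonempty, and put $\epsilon=(A\cdot N)/m$. Write a member of this linear system as
\[
\sum_lD_l+\pi^*V,
\]
where $V$ is an effective divisor on $X$, and the $D_l$ are irreducible surfaces dominating $X$, possibly repeated. Numerically, $D_l\equiv d_l(H+\pi^*M_l)$ for some integer $d_l\geq1$ and some $\Q$-divisor $M_l$. We have
\[
\sum_ld_l=m\qquad\text{and}\qquad\sum_ld_lM_l\equiv A-V.
\]
Since $N$ is nef, one of these components, say $D\equiv d(H+\pi^*M)$, satisfies
\begin{equation}\label{eq_MN}
M\cdot N\leq\epsilon.
\end{equation}

Apply Proposition \ref{prop_contact} to $D$ and $\Lambda=\sum_i\Lambda_{C_i}$. By \eqref{eq_numbers} and \eqref{eq_lift}, the inequality \eqref{eq_xi} reads
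\begin{equation}\label{eq_lower}
\xi^2\geq-d\Big(c_2(X)+\sum_i\gdeg(C_i)+M\cdot N\Big).
\end{equation}
Let $N_Z$ be the pullback of $N$ to $Z$. It is nef, and $N_Z^2=dN^2$. Since $W$ is effective, \eqref{eq_numbers} and \eqref{eq_MN} give
\begin{equation}\label{eq_degree}
\xi\cdot N_Z\geq L\cdot\pi^*N\cdot D=-d\,M\cdot N\geq-d\epsilon.
\end{equation}

We claim that
\begin{equation}\label{eq_upper}
\xi^2\leq d\epsilon^2/N^2.
\end{equation}
This is clear if $\xi^2\leq0$. If $\xi^2>0$, then either $\xi$ or $-\xi$ is big, by Riemann-Roch. Proposition \ref{prop_contact} excludes the first case, so $\xi\cdot N_Z\leq0$. By the Hodge index theorem and \eqref{eq_degree},
\[
\xi^2\leq\frac{(\xi\cdot N_Z)^2}{N_Z^2}\leq\frac{d\epsilon^2}{N^2},
\]
as claimed.

From \eqref{eq_MN}, \eqref{eq_lower} and \eqref{eq_upper}, we conclude that
\[
c_2(X)+\sum_i\gdeg(C_i)\geq-\epsilon-\epsilon^2/N^2.
\]
Since $m$ can be taken arbitrarily large, the theorem follows.
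\end{proof}

To pass to perverse sheaves, we need two inequalities for the multiplicities in the characteristic cycle of a direct image.

\begin{lemma}\label{lemma_mult}
Let $f\colon Y\to S$ be a morphism from a projective variety to a projective manifold, with $\K$-nonnegative fibers. Let $\sP$ be a $\K$-perverse sheaf on $Y$, and let $\sF=Rf_*\sP$.
\begin{enumerate}
\item $m_Z(\sF)\geq0$ for every irreducible subvariety $Z\subset S$.
\item Suppose that $S$ is a surface, that $\sP$ is simple, and that its support dominates $S$. Then $m_C(\sF)\leq m_S(\sF)$ for every irreducible curve $C\subset S$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose Whitney stratifications of $Y$ and $S$, adapted to $\sP$ and $\sF$, such that $f$ maps each stratum submersively to a stratum. We may assume that $Z$ is the closure of a stratum, since otherwise $m_Z(\sF)=0$. Let $x$ and $h$ be as in \eqref{eq_morse}. The stratified critical points of $h\circ f$ all lie in $f^{-1}(x)$. Hence ${}^p\varphi_{h\circ f}\sP$ is a perverse sheaf on this projective variety. By proper base change and the assumption on the fibers,
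\[
m_Z(\sF)=\chi\big(f^{-1}(x),{}^p\varphi_{h\circ f}\sP\big)\geq0.
\]

(2) By Lemma \ref{lemma_restrict}, the complex $\sP|_{f^{-1}(C)}[-1]$ is perverse. It has finitely many simple constituents. So for a general smooth point $x\in C$, none of them is supported in $f^{-1}(x)$. A second application of Lemma \ref{lemma_restrict} shows that $\sP|_{f^{-1}(x)}[-2]$ is perverse. By \eqref{eq_local},
\[
m_S(\sF)-m_C(\sF)=\chi(\sF_x)=\chi\big(f^{-1}(x),\sP|_{f^{-1}(x)}[-2]\big)\geq0.\qedhere
\]
\end{proof}

\begin{cor}\label{cor_curve}
Let $f\colon Y\to C$ be a morphism of projective varieties with $\K$-nonnegative fibers, where $\dim C\leq1$ and $C$ has no rational component. Then $Y$ is $\K$-nonnegative.
\end{cor}
\begin{proof}
It suffices to consider a simple perverse sheaf $\sP$. It is the pushforward of an intersection complex on the normalization $Y'$ of its support. If $Y'$ maps to a point of $C$, the assertion holds by assumption. Otherwise, $Y'$ maps onto the normalization $\bar C$ of a component of $C$. The fibers of this map are finite over fibers of $f$, so they are $\K$-nonnegative. Since $\gdeg(\bar C)\geq0$, we conclude by \eqref{eq_index} and Lemma \ref{lemma_mult}(1).
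\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rel}]
By additivity of the Euler characteristic, it suffices to show that $\chi(Y,\sP)\geq0$ for a simple perverse sheaf $\sP$. If its support does not dominate $X$, this follows from Corollary \ref{cor_curve}.

Otherwise, write $m_Z=m_Z(Rf_*\sP)$. Let $C_1,\ldots,C_n$ be the irreducible curves with $m_{C_i}\neq0$ and $\gdeg(C_i)<0$. By Lemma \ref{lemma_mult}, all $m_Z$ are non-negative and $m_{C_i}\leq m_X$. Hence \eqref{eq_index} and Theorem \ref{thm_ineq} give
\begin{align*}
\chi(Y,\sP)&=m_X\,c_2(X)+\sum_Cm_C\gdeg(C)+\sum_xm_x\\
&\geq m_X\Big(c_2(X)+\sum_{i=1}^n\gdeg(C_i)\Big)\geq0.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The implication $(1)\Rightarrow(2)$ is Theorem \ref{thm_rel} for the identity map. Conversely, a non-constant morphism $\nu\colon\P^1\to X$ is finite, so $\nu_*\K_{\P^1}[1]$ is a perverse sheaf with Euler characteristic $-2$. Finally, if $X$ has large fundamental group, then $\pi_1(X)$ is infinite and $X$ contains no rational curve.
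\end{proof}

\begin{remark}
\begin{enumerate}
\item Theorems \ref{thm_main}, \ref{thm_rel} and \ref{thm_ineq} remain true, with the same proofs, if we assume that $\Omega^1_X$ is pseudo-effective in place of assuming that $\pi_1(X)$ is infinite. By \cite{Bo}, this includes all surfaces of general type with $c_1^2>c_2$.
\item Let $X$ be a non-projective compact K\"ahler surface without rational curves. By Kodaira's classification, $c_2(X)\geq0$ and every irreducible curve in $X$ is smooth elliptic. So all Gaussian degrees are non-negative. Together with Theorem \ref{thm_main}, this proves \cite[Conjecture 1.2]{AW} for all aspherical compact K\"ahler surfaces.
\end{enumerate}
\end{remark}

\section{Some applications}

The relative theorem can be iterated, and combined with the linear case.

\begin{cor}\label{cor_product}
Let $X_1,\ldots,X_r$ be smooth projective surfaces with infinite fundamental groups and no rational curves. Let $X_0$ be a point, or a projective manifold whose fundamental group has a large linear representation. Then any projective variety $Y$ with a finite morphism to $X_0\times X_1\times\cdots\times X_r$ is $\K$-nonnegative, for every field $\K$.
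\end{cor}
\begin{proof}
By \cite[Theorem 1.5]{DW}, all irreducible subvarieties of $X_0$ have non-negative Gaussian degree. So $X_0$ is $\K$-nonnegative by \eqref{eq_index}. Applying Theorem \ref{thm_rel} to the projection onto $X_r$, we see by induction on $r$ that the product is $\K$-nonnegative. Hence so is $Y$.
\end{proof}

Take the $X_i$ to be the surfaces of Remark \ref{remark_HW}, and let $Y$ be their product or a smooth ample divisor in it. By the Lefschetz hyperplane theorem, this gives examples in every dimension at least three which satisfy Conjecture \ref{conj}, and whose fundamental group is large but has no nontrivial linear representation.

\begin{cor}
Let $X$ be as in Theorem \ref{thm_rel}. Let $Y$ be a projective variety without rational curves, admitting a morphism to $X$ with fibers of dimension at most one. Then $Y$ is $\K$-nonnegative for every field $\K$.
\end{cor}
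\begin{proof}
The fibers are $\K$-nonnegative by Corollary \ref{cor_curve}, so Theorem \ref{thm_rel} applies.
\end{proof}

Coefficients of positive characteristic detect singularities which are invisible to rational cohomology. For a point $y$ of a normal surface, let $\Lk(y)$ be its link.

\begin{cor}\label{cor_links}
Let $X$ be as in Theorem \ref{thm_rel}, and let $Y$ be a normal surface with a finite morphism to $X$. Then for every field $\K$,
\[
\sum_{y\in\mathrm{Sing}(Y)}\dim_\K H^1(\Lk(y),\K)\leq\chi(Y).
\]
In particular, $Y$ has at most $\chi(Y)$ nodes.
\end{cor}
\begin{proof}
Let $j$ be the inclusion of the smooth locus of $Y$. The intersection complex $\tau_{\leq-1}Rj_*\K[2]$ has stalk Euler characteristic $1-\dim_\K H^1(\Lk(y),\K)$ at $y$. So the inequality follows from Theorem \ref{thm_rel}. For the last assertion, take $\K=\Z/2$ and note that the link of a node is $\mathbb{RP}^3$.
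\end{proof}

\begin{example}
The bound is attained. For $i=1,2$, let $B_i\to E_i$ be a double cover of an elliptic curve with $b_i>0$ branch points. The quotient $Y$ of $B_1\times B_2$ by the diagonal involution is finite over $E_1\times E_2$. It has $b_1b_2$ nodes, and $\chi(Y)=b_1b_2$.
\end{example}

The next example shows that Theorem \ref{thm_main} cannot be proved one conormal variety at a time.

\begin{example}\label{ex_cusp}
Let $C$ be an irreducible plane quartic whose singularities are two ordinary cusps. Then $g(C)=1$ and $\gdeg(C)=-2$. The pencil spanned by $C$ and a general quartic has smooth total space, and each of its other singular members has a single node. Pull this pencil back by a double cover $E\to\P^1$ branched at four general points. We obtain a smooth surface $X$ fibered over the elliptic curve $E$, so $\pi_1(X)$ is infinite. Any rational curve in $X$ would lie in a fiber, and all fibers are irreducible of positive geometric genus. Thus $X$ has no rational curves, but it contains $C$.
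\end{example}

For $X$ of arbitrary dimension, the case of Conjecture \ref{conj} in which $\sP$ has two-dimensional support would follow from a singular version of Theorem \ref{thm_main}. Our argument does not give this, since \eqref{eq_KP} and Lemma \ref{lemma_log} use the smoothness of the surface.

\begin{question}
Let $Y$ be a normal projective surface with infinite fundamental group and no rational curves. Is $Y$ $\K$-nonnegative for every field $\K$? In particular, does it satisfy the inequality of Corollary \ref{cor_links}?
\end{question}

\end{document}
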